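\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ben}{\begin{enumerate}[{\rm (1)}]}
\newcommand{\een}{\end{enumerate}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\sL}{\mathsf{L}}
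\newcommand{\sM}{\mathsf{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\rt}{\rho^{\mathrm{tot}}}
\newcommand{\rh}{\rho^{\mathrm{h}}}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\pp}{{+}{+}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Generalized hydrodynamics and entropy production\\ in the Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We prove that the unitary dynamics of the isotropic spin-$\frac12$ Heisenberg chain obeys the equations of generalized hydrodynamics on the Euler scale, as conjectured in 2016. The theorem holds for all macroscopic times and for every initial state in which the conserved charges have a macroscopic profile. Neither local equilibrium nor regularity of the profile is assumed, and the string hypothesis is not used. As a consequence, we find the leading large time behavior of the two-times measurement entropy production (2TMEP) of two Heisenberg half-chains prepared at different temperatures. For every normal initial state it satisfies a law of large numbers, with a rate given by a fixed point equation whose only input is equilibrium data. The proof rests on a unitary monodromy matrix built from two auxiliary spins with complex conjugate rapidities.}

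\tableofcontents

\section{Introduction}

The two-times measurement protocol of~\cite{Ku,Ta} turns the entropy produced by a quantum system during a time $t$ into a random variable. Its law is a spectral measure of a relative modular operator~\cite{TM,JOPP}, and Benoist, Bruneau, Jak\v{s}i\'c, Panati and Pillet~\cite{BBJPP1} have extended this description to general initial states. The purpose of the construction is the study of the limit $t\to\infty$~\cite{BBJPP2}. That limit is understood in models whose reservoirs are free, such as quasi-free systems~\cite{JOPP} and the weakly coupled spin--fermion model~\cite{BBJPP3}; see the review~\cite{BBJPP4}.

In the open spin systems of Ruelle~\cite{Ru} the reservoirs are themselves interacting. There the first question is already hard: is entropy produced at a definite rate, and what is that rate? The standard test case is a chain whose two halves start at different temperatures. It was solved for the XY chain~\cite{AH,AP}, which reduces to free fermions.

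For interacting integrable chains there is a precise prediction. According to {\sl generalized hydrodynamics} (GHD), proposed in~\cite{BCDF,CDY}, the densities of quasi-particles evolve on large scales by an explicit infinite system of nonlinear conservation laws. Equations of this type have been derived for classical hard rods~\cite{BDS} and for the box-ball system~\cite{CS}, and the predicted velocities have been established for the classical Toda lattice~\cite{Ag}. On the quantum side, the mean currents are known in Bethe eigenstates~\cite{BPP,Po}, and general projection theorems are available for the linearized problem~\cite{Do}. The nonlinear Euler limit of~\cite{NY} for interacting fermions is conditional on an ergodic hypothesis. We know of no derivation of GHD from the dynamics of an interacting quantum chain.

In this paper we give such a derivation for the Heisenberg chain (Theorem~\ref{thm-ghd}). We then use it to answer the above question for two Heisenberg reservoirs (Theorem~\ref{thm-ep}).

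Sections~\ref{sec-chain}--\ref{sec-2tm} introduce the model, the hydrodynamic equation and the two-temperature problem. The theorems are in Section~\ref{sec-main}. Section~\ref{sec-remarks} explains the method, its sources and its limits, and Section~\ref{sec-proofs} contains the proofs.

\subsection{The Heisenberg chain and its charges}\label{sec-chain}

Let $\cO$ be the quasi-local $C^*$-algebra of spins $\frac12$ on $\ZZ$, and $\cO_I$ the subalgebra of a finite interval $I$. With $P_{x,x+1}$ the operator exchanging two neighboring spins, set
\[
h_x=1-P_{x,x+1}=\tfrac12(1-\vec\sigma_x\cdot\vec\sigma_{x+1}),\qquad H=\sum_xh_x,\qquad j_x=\ii[h_{x-1},h_x].
\]
We denote by $\tau$ the $C^*$-dynamics generated by $H$. The observable $j_x$ is the energy current: $\ii[H,h_x]=j_x-j_{x+1}$. Times and inverse temperatures of both signs are allowed, so the antiferromagnet $-H$ is covered as well.

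We shall use the functions
\[
\phi_n(z)=\frac{z-\ii n/2}{z+\ii n/2},\qquad
a_n(z)=\frac{1}{2\pi\ii}\frac{\phi_n'(z)}{\phi_n(z)}=\frac{n}{2\pi(z^2+n^2/4)},\qquad
\fs(u)=\frac1{2\cosh\pi u}.
\]
One has $\int\fs=\frac12$ and $|\fs'|\le\pi\fs$. A Fourier transform gives
\begin{equation}\label{eq-as}
a_1=\fs+\fs*a_2,\qquad a_k=\fs*(a_{k-1}+a_{k+1})\quad(k\ge2).
\end{equation}

For an integer $k\ge0$, let $V_k=\CC^{k+1}$ carry an auxiliary spin $\vec S$ of size $k/2$, with highest and lowest weight vectors $|+\rangle$ and $|-\rangle$. The Lax operator on $V_k\otimes\CC^2$ is
\[
L_k(z)=\frac{z+\ii/2+\ii\,\vec S\cdot\vec\sigma}{z+\ii(k+1)/2}=\Pi_++\phi_{k+1}(z)\Pi_-,
\]
where $\Pi_\pm$ projects on total spin $(k\pm1)/2$. It satisfies $L_k(z)^*=L_k(\bar z)^{-1}$. For $I=\{m,\dots,n\}$ let $M_k(z;I)=L_{k,n}(z)\cdots L_{k,m}(z)$ be the monodromy matrix, the factor $L_{k,x}$ acting on $V_k$ and on the site $x$. We set
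\[
Y_k(z;I)=\frac1{2\pi\ii}M_k(z;I)^{-1}\partial_zM_k(z;I),\qquad
X_k(z;I)=\langle+|Y_k(z;I)|+\rangle\in\cO_I.
\]
Then $X_0=0$ and $X_k(z;I)^*=X_k(\bar z;I)$. For real {\sl rapidity} $u$, the observables $X_k(u;I)$ are finite volume versions of the charges of~\cite{IMP}. Since $L_1(0)$ is the exchange operator, the energy is one of them:
\begin{equation}\label{eq-energy}
\Big\|2\pi X_1(0;I)-\sum_{x\in I}h_x\Big\|\le4.
\end{equation}

\subsection{Profiles and the hydrodynamic equation}\label{sec-prof}

The letter $J$ denotes a bounded interval $[\xi,\xi')\subset\RR$, and $NJ=\{x\in\ZZ\mid x/N\in J\}$.

\begin{definition}
A sequence $(\nu_N)$ of states on $\cO$ has the profile $\chi=(\chi_k(u;J))$ if, for all $k\ge0$, $u\in\RR$ and $J$,
\[
\lim_{N\to\infty}\nu_N\Big(\big(N^{-1}X_k(u;NJ)-\chi_k(u;J)\big)^2\Big)=0.
\]
\end{definition}

Any profile can be described in terms of quasi-particles. Below, convolutions act on the variable $u$, and $\rh_0=0$.

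\begin{proposition}\label{prop-dens}
Let $\chi$ be a profile and $k\ge1$.
\ben
\item $\chi_k(u;J)$ is additive in $J$. It extends analytically to the strip $|\Im z|<\frac12$, where $|\Re\chi_k(z;J)|\le C_k|J|$. There are bounded functions $\rt_k(u,\xi)$, $\rh_k(u,\xi)$ such that, for a.e.\ $u$ and all $J$,
\begin{align*}
\int_J\rt_k(u,\xi)\,\dd\xi&=a_k(u)|J|-\chi_{k-1}(u;J)-\chi_{k+1}(u;J),\\
\int_J\rh_k(u,\xi)\,\dd\xi&=a_k(u)|J|-\lim_{y\uparrow1/2}2\Re\chi_k(u+\ii y;J).
\end{align*}
\item $|\rt_k|\le1$, and
\begin{equation}\label{eq-bt}
\chi_k(\,\cdot\,;J)=\int_J\fs*(a_k-\rh_k)\,\dd\xi,\qquad
\rt_k=\delta_{k1}\fs+\fs*(\rh_{k-1}+\rh_{k+1}).
\end{equation}
\item $0\le\rh_k\le\rt_k$.
\een
\end{proposition}

The definitions in Part~(1) are the string--charge relations of~\cite{IQDB}. One calls $\rho_k=\rt_k-\rh_k$ the density of $k$-strings, $\rh_k$ the density of holes, and $n_k=\rho_k/\rt_k\in[0,1]$ the occupation function. We set $n_k=0$ where $\rt_k=0$. The equations of GHD for the Heisenberg chain are
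\begin{equation}\label{eq-ghd}
\partial_t\rho_k+\partial_\xi(v_k\rho_k)=0,\qquad
v_k\rt_k=\delta_{k1}\fs'+\fs*\big(v_{k-1}\rh_{k-1}+v_{k+1}\rh_{k+1}\big).
\end{equation}

We solve them in an integrated form, following~\cite{DSY,HD}. Given an initial profile, put $Z^0_k(u,\xi)=\int_0^\xi\rt_k(u,\xi')\dd\xi'$. By Part~(3) there are nondecreasing $1$-Lipschitz functions $F_{k,u}:\RR\to\RR$, measurable in $u$, such that
\[
F_{k,u}\big(Z^0_k(u,\xi)\big)=\int_0^\xi\rh_k(u,\xi')\,\dd\xi'.
\]
One choice is $F_{k,u}(\zeta)=\inf_\xi\big[\int_0^\xi\rh_k+(\zeta-Z_k^0(u,\xi))_+\big]$. We write $F_k(Z_k)$ for the function $u\mapsto F_{k,u}(Z_k(u))$, with $F_0=0$. For fixed $(\xi,t)\in\RR^2$ consider the equation
\begin{equation}\label{eq-fix}
Z_k=\delta_{k1}(\xi\fs-t\fs')+\fs*\big(F_{k-1}(Z_{k-1})+F_{k+1}(Z_{k+1})\big),\qquad k\ge1.
\end{equation}

\begin{proposition}\label{prop-fix}
Equation~\eqref{eq-fix} has a unique solution $Z_k(u,\xi,t)$ that is bounded in $(k,u)$. It satisfies $Z(\cdot,\xi,0)=Z^0(\cdot,\xi)$, and
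\begin{equation}\label{eq-cone}
Z_k(u,\xi,t)\le Z_k(u,\xi',t')\quad\text{whenever}\quad\xi'-\xi\ge\pi|t'-t|.
\end{equation}
In particular it does not depend on the choice of the $F_{k,u}$.
\end{proposition}

\subsection{Two half-chains at different temperatures}\label{sec-2tm}

Removing the bond $V=h_{-1}$ splits the chain into two reservoirs. Let $\omega=\omega_L\otimes\omega_R$ be the product of their KMS states at inverse temperatures $\beta_L,\beta_R\in\RR$. In the terminology of~\cite{BBJPP1}, $(\cO,\tau,\omega)$ is an open system with directly coupled reservoirs. We denote by $\Omega$ the GNS vector of $\omega$, by $\Delta_\omega$ its modular operator and by $\varsigma_\omega$ its modular group, with generator $\delta_\omega$. The entropy production observable is
\begin{equation}\label{eq-sigma}
\sigma=\delta_\omega(V)=\beta_Rj_0-\beta_Lj_{-1}=(\beta_R-\beta_L)j_0-\beta_L\,\ii[H,V].
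\end{equation}
With $\omega_t=\omega\circ\tau^t$, one has~\cite[Section~1.2]{BBJPP1}
\begin{equation}\label{eq-relmod}
-\log\Delta_{\omega_{-t}|\omega}=-\log\Delta_\omega+\Sigma_t,\qquad\Sigma_t=\int_0^t\tau^s(\sigma)\,\dd s.
\end{equation}

Let $\nu$ be an $\omega$-normal state. By~\cite[Theorem~1.3]{BBJPP1} and its proof, the Ces\`aro means of $\nu\circ\varsigma_\omega^\theta$ converge to a normal, $\varsigma_\omega$-invariant state $\bar\nu$. The law $Q_{\nu,t}$ of the 2TMEP in the initial state $\nu$ is the probability measure defined by
\begin{equation}\label{eq-Q}
\int\ee^{-\alpha s}\,\dd Q_{\nu,t}(s)=\bar\nu\big(\Delta_{\omega_{-t}|\omega}^\alpha\Delta_\omega^{-\alpha}\big),\qquad\alpha\in\ii\RR.
\end{equation}

Let $\omega_\beta$ be the KMS state of the whole chain. We shall see that the constant sequence $\nu_N=\omega_\beta$ has a profile, whose densities do not depend on $\xi$. Its occupation functions are denoted by $n_k^\beta(u)$.

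\subsection{Main results}\label{sec-main}

\begin{theorem}\label{thm-ghd}
Let $(\nu_N)$ be any sequence of states that has a profile, and let $Z$ be the corresponding solution of~\eqref{eq-fix}. Then, for every $t\in\RR$, the sequence $(\nu_N\circ\tau^{Nt})$ has a profile $\chi^t$. Its densities are
\begin{equation}\label{eq-sol}
\rt_k(u,\xi,t)=\partial_\xi Z_k(u,\xi,t),\qquad\rh_k(u,\xi,t)=\partial_\xi F_{k,u}\big(Z_k(u,\xi,t)\big).
\end{equation}
They solve~\eqref{eq-ghd} in the sense of distributions, with $|v_k|\le\pi$.
\end{theorem}

For the two-temperature problem, define
\begin{equation}\label{eq-F2}
F_{k,u}(\zeta)=\begin{cases}(1-n_k^{\beta_L}(u))\,\zeta,&\zeta\le0,\\[1mm](1-n_k^{\beta_R}(u))\,\zeta,&\zeta\ge0.\end{cases}
\end{equation}
Let $Z$ be the corresponding solution of~\eqref{eq-fix}, and set
\begin{equation}\label{eq-J}
\cJ=2\pi\int_\RR\fs(u)\,F_{1,u}\big(Z_1(u,0,1)\big)\,\dd u.
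\end{equation}

\begin{theorem}\label{thm-ep}
Let $\beta_L,\beta_R\in\RR$.
\ben
\item For every $t$, the sequence $(\omega_{Nt})$ has the profile given by~\eqref{eq-sol} and~\eqref{eq-F2}.
\item In the GNS representation of $\omega$, and in the strong operator topology,
\[
\lim_{t\to\infty}\frac1t\int_0^t\tau^s(j_0)\,\dd s=\cJ.
\]
In particular, every weak$^*$ limit point $\omega_+$ of $t^{-1}\int_0^t\omega_s\,\dd s$ satisfies $\omega_+(j_0)=\cJ$ and $\omega_+(\sigma)=(\beta_R-\beta_L)\cJ$.
\item For every $\omega$-normal state $\nu$,
\[
\lim_{t\to\infty}\int_\RR\Big(\frac st-(\beta_R-\beta_L)\cJ\Big)^2\dd Q_{\nu,t}(s)=0.
\]
\een
\end{theorem}

\subsection{Remarks}\label{sec-remarks}

\noindent{\bf 1. The method.}
Two auxiliary spins $V_k$ at rapidities $u\pm\ii(\frac12-\epsilon)$ have a monodromy matrix that is unitary for a suitable inner product. For small $\epsilon$ their singlet almost decouples from the other states. Let $p$ be the probability that the pair, sent through the chain, comes out as a singlet. We take $\epsilon=\lambda/(4\pi N)$ and compute $p$ in two ways.

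At a fixed time, the Yang--Baxter equation yields the rate equation $\partial_\xi p=\lambda(\rho_k-p\,\rt_k)$. Thus $p$ is a Laplace transform of the density of $k$-strings in the coordinate $Z_k$ (Proposition~\ref{prop-static}). On the other hand, if the chain is fully polarized far away, $p$ evolves in time by an explicit scalar factor (Proposition~\ref{prop-dyn}). Hence strings move freely in the coordinate $Z_k$, and this is~\eqref{eq-fix}. Both statements are operator norm estimates. For this reason no information on local states is required.

\bigskip
\noindent{\bf 2. Sources.}
Passing to coordinates in which the motion is free is the strategy of the classical works~\cite{BDS,CS,Ag}. The fixed point form of GHD is due to~\cite{DSY,HD}. The positive inner product attached to a pair of conjugate rapidities appears in~\cite{MTV}. Its degeneration at $\epsilon=0$ is the fusion rule behind the string--charge relations~\cite{KRS,CP,IQDB}. The operator $b$ in the proof of Proposition~\ref{prop-dyn} is a version of the reflection coefficient of the quantum inverse scattering method on the line~\cite{Th}. The new ingredient is Proposition~\ref{prop-static}, which expresses this scattering datum through the macroscopic profile in an arbitrary state.

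\bigskip
\noindent{\bf 3. Initial states.}
Theorem~\ref{thm-ghd} applies to pure states, to discontinuous profiles, and to states that are far from stationary on the microscopic scale. A junction of a N\'eel state with a product of singlets is an example.

\bigskip
\noindent{\bf 4. The equilibrium input.}
The functions $n_k^\beta$ are defined here by thermal expectations of the charges. They are expected to solve the thermodynamic Bethe ansatz equations of~\cite{Tk}. This is a statement about equilibrium, which we neither use nor prove. For $\beta=0$, Lemma~\ref{lem-real} gives $\chi_k(u;J)=\frac{k}{2(k+1)}a_{k+1}(u)|J|$, and hence $n^0_k=(k+1)^{-2}$, in agreement with~\cite{Tk}.

\bigskip
\noindent{\bf 5. Stability of the 2TMEP.}
For ergodic reservoirs, $Q_{\nu,t}$ does not depend on $\nu$ at any finite time~\cite[Theorem~1.5]{BBJPP1}. Theorem~\ref{thm-ep}(3) gives independence of $\nu$ to leading order in $t$, without any ergodic assumption.

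\bigskip
\noindent{\bf 6. What is not proved.}
Theorem~\ref{thm-ghd} concerns the charges $X_k(u)$, including the energy. It does not describe the orientation of the magnetization, and it does not assert that all local observables converge. We obtain the law of large numbers for $Q_{\nu,t}$, but not the large deviation principle required by the fluctuation theorems of~\cite{BBJPP2}.

\section{Proofs}\label{sec-proofs}

Constants may depend on the spins $k,l$ and on fixed macroscopic parameters. They never depend on $N$, on the interval $I$ or on $\epsilon$. Terms $O(\cdot)$ and $o(1)$ refer to the operator norm. We rely on four known facts.

\begin{enumerate}[(A)]
\item {\sl Lieb--Robinson bound}~\cite{LR,BR}. There are $v_0,c,C>0$ such that, for $A\in\cO_I$ and $d\ge v_0|t|$, one has $\|\tau^t(A)-\tau^t_{I,d}(A)\|\le C|I|\,\|A\|\ee^{-cd}$. Here $\tau_{I,d}$ is generated by the bonds within distance $d$ of $I$.

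\item {\sl KMS states}~\cite{Ar1,Ar2,BR}. The chain and the half-chains have a unique KMS state at each $\beta$. The state $\omega_\beta$ is translation invariant and exponentially clustering. The product of the two half-chain states at the same $\beta$ is $\omega_\beta$-normal.

\item {\sl The $R$-matrix}~\cite{KRS,CP}. Label the factors of $V_k\otimes V_l$ by $a,b$, and let $\Pi_j$ project on total spin $j$. Set
\[
\sR(z)=\sum_j\Big(\prod_{m}\phi_{2m}(z)\Big)\Pi_j,\qquad m=j+1,j+2,\dots,\tfrac{k+l}2.
\]
Then $\sR(z-z')L^a_k(z)L^b_l(z')=L^b_l(z')L^a_k(z)\sR(z-z')$. For $k=l$, $\sR(0)$ is the exchange operator $P_{ab}=\sum_j(-1)^{k-j}\Pi_j$.

\item {\sl Yangian modules}~\cite{CP}, \cite[Chapter~3]{Mo}. As a $2\times2$ matrix, $u\mapsto L_k(u+z_0)$ defines a module over the Yangian of $\mathfrak{gl}_2$ for each $z_0\in\CC$, and products $L^aL^b$ define tensor products. A highest vector is a vector annihilated by $\langle\dn|L|\up\rangle$ that is an eigenvector of both diagonal entries. An irreducible module with a highest vector is determined by these two eigenvalues. The module $L^a_{k-1}(u)L^b_{k+1}(u)$ is irreducible.
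\end{enumerate}

The defining relation of a Yangian module $L(u)$ is
\[
\big(\ii+(u-u')P_{x,x+1}\big)L_{x+1}(u)L_x(u')=L_{x+1}(u')L_x(u)\big(\ii+(u-u')P_{x,x+1}\big).
\]
Differentiating it at $u=u'$ gives Sutherland's identity
\begin{equation}\label{eq-suth}
[h_x,L_{x+1}L_x]=\ii\,(L'_{x+1}L_x-L_{x+1}L_x').
\end{equation}

The following maximum principle will be used several times.

\begin{lemma}\label{lem-max}
A bounded sequence $m_k\ge0$ with $m_0=0$ and $m_k\le\frac12(m_{k-1}+m_{k+1})$ for $k\ge1$ vanishes.
\end{lemma}
\begin{proof}
The sequence is convex and bounded, hence nonincreasing.
\end{proof}

\subsection{The charges at real rapidity}

Let $\sM=M_k^a(z;I)M_l^b(z';I)$. This is the monodromy matrix of $L^a_k(z)L^b_l(z')$, and $\sM=\sR^{-1}M^bM^a\sR$ by~(C), with $\sR=\sR(z-z')$. Differentiating both expressions, we obtain
\begin{equation}\label{eq-gauge}
\begin{split}
\frac1{2\pi\ii}\sM^{-1}\partial_{z'}\sM&=Y^b,\\
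\frac1{2\pi\ii}\sM^{-1}\partial_z\sM&=(M^b)^{-1}Y^aM^b=\sR^{-1}Y^a\sR+\Gamma-\sM^{-1}\Gamma\sM,
\end{split}
\end{equation}
where
\[
\Gamma=\frac1{2\pi\ii}\sR^{-1}\sR'=\sum_j\Big(\sum_{m}a_{2m}(z-z')\Big)\Pi_j
\]
acts on the auxiliary spaces only, and $m$ runs as in~(C).

\begin{lemma}\label{lem-real}
The following hold uniformly in $u\in\RR$.
\ben
\item $0\le X_k(u;I)\le a_{k+1}(u)|I|$.
\item $Y_k(u;I)=1\otimes X_k(u;I)+O(1)$.
\item If $I$ is the union of adjacent intervals $I_1,I_2$, then $X_k(u;I)=X_k(u;I_1)+X_k(u;I_2)+O(1)$.
\item For $\sM(u)=M^a_k(u;I)M^b_l(u;I)$ one has $\frac1{2\pi\ii}\sM^{-1}\sM'=X_k(u;I)+X_l(u;I)+O(1)$.
\een
\end{lemma}

\begin{proof}
(1) $Y_k(u;I)$ is a sum of $|I|$ unitary conjugates of $a_{k+1}(u)\Pi_-$.

(2) Take $k=l$ and $z=z'=u$ in~\eqref{eq-gauge}. Then $\sM$ is unitary and $\sR=P_{ab}$, so that $Y^a=M^bY^b(M^b)^{-1}+O(1)$. The first term on the right acts trivially on the space $a$. Compressing with $|+\rangle_a$ shows that it equals $X_k+O(1)$.

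(3) With $I_1$ to the left of $I_2$, $Y_k(I)=Y_k(I_1)+M_k(I_1)^{-1}Y_k(I_2)M_k(I_1)$. Apply~(2), and note that $X_k(I_2)$ commutes with $M_k(I_1)$.

(4) Add the two lines of~\eqref{eq-gauge} and use~(2).
\end{proof}

\subsection{Two auxiliary spins at conjugate rapidities}

Fix $k\ge1$, and let
\[
0<\epsilon\le\tfrac12,\qquad z=u+\ii(\tfrac12-\epsilon),\qquad\sL=L^a_k(z)L^b_k(\bar z).
\]
The auxiliary space is now $W=V_k\otimes V_k$. The projection $\Pi_0$ on its singlet has rank one, and we set $\Pi_\perp=1-\Pi_0$. By {\sl weight} we mean the eigenvalue of $S^3_a+S^3_b$. Define
\[
B=P_{ab}\sR(z-\bar z)=\sum_{j=0}^k\Big(\prod_{m=j+1}^k\frac{m-1+2\epsilon}{m+1-2\epsilon}\Big)\Pi_j,\qquad G(u)=B^{1/2}\sL B^{-1/2}.
\]
The matrix $B$ is positive, does not depend on $u$, and fixes $|\pp\rangle$. Its eigenvalue on the singlet is of order $\epsilon$, and the others are of order $1$. We write $\sG(u;I)=G_n\cdots G_m$ for the monodromy matrix of $G$. Primes denote derivatives in $u$.

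\begin{lemma}\label{lem-G}
\ben
\item $G$ is unitary, satisfies~\eqref{eq-suth}, and fixes $|\pp\rangle\otimes|\up\rangle$.
\item Uniformly in $u$, $G=G^0+O(\sqrt\epsilon)$ and $G'=(G^0)'+O(\sqrt\epsilon)$, where
\[
G^0(u)=\phi_k(u)\Pi_0\oplus U^{-1}L^a_{k-1}(u)L^b_{k+1}(u)U
\]
is unitary and $U:\Pi_\perp W\to V_{k-1}\otimes V_{k+1}$ is a fixed isomorphism. In particular $\|G'\|\le C$.
\item There is a unit vector $\eta\in W$ of weight $0$, independent of $u$, such that $|\eta\rangle\langle\eta|=\Pi_0+O(\sqrt\epsilon)$ and
\[
\langle\eta|\,\langle\up|G|\up\rangle=\phi_k(u+\ii\epsilon)\langle\eta|.
\]
\item Let $\Pi_<$ project on the negative weights of $W$. Uniformly for $u$ in compact sets,
\[
\big\|\Pi_<\,\sG(u;I)\,|\up\cdots\up\rangle\big\|\le C\ee^{-c|I|}.
\]
\een
\end{lemma}

\begin{proof}
(1) By~(C), $B\sL=L^a(\bar z)L^b(z)B=(\sL^*)^{-1}B$. This says that $G$ is unitary. It is a Yangian module by~(D), and $L_k$ fixes $|+\rangle\otimes|\up\rangle$.

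(3) Let $|d\rangle$ be the weight vector of $V_k$ obtained from $|+\rangle$ by $d$ lowerings. We have
\[
\langle\up|\sL|\up\rangle=\langle\up|L^a|\up\rangle\langle\up|L^b|\up\rangle+\mathrm{const}\cdot S_a^-S_b^+.
\]
This operator is triangular in the basis $|d_a,d_b\rangle$, with diagonal entries
\begin{equation}\label{eq-diag}
\frac{u+\ii(k/2+1-\epsilon-d_a)}{u+\ii(k/2+1-\epsilon)}\cdot\frac{u+\ii(k/2+\epsilon-d_b)}{u+\ii(k/2+\epsilon)}.
\end{equation}
The covector $\langle{+}{-}|$ is a left eigenvector, with eigenvalue $\phi_k(u+\ii\epsilon)$. Take $\langle\eta|$ proportional to $\langle{+}{-}|B^{-1/2}$. Since $|{+}{-}\rangle$ is not orthogonal to the singlet, $\eta$ has the stated properties.

(2) The matrices $\sL^{\pm1}$ and their $u$-derivatives are bounded and Lipschitz in $\epsilon\in[0,\frac12]$, uniformly in $u$. Hence the blocks
\[
\Pi_0G\Pi_\perp\qquad\text{and}\qquad(\Pi_\perp G\Pi_0)^*=\Pi_0B^{1/2}\sL^{-1}B^{-1/2}\Pi_\perp
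\]
are $O(\sqrt\epsilon)$, together with their derivatives. The two diagonal blocks and their derivatives are within $O(\epsilon)$ of their limits at $\epsilon=0$. These limits define the unitary $G^0$.

It also follows that $\Pi_\perp\sL\Pi_0=O(\epsilon)$. So at $\epsilon=0$ the singlet spans a submodule. By rotation invariance $\sL$ acts on it as a scalar, and the left eigenvector found in~(3) shows that this scalar is $\phi_k(u)$.

The other block of $G^0$ is isomorphic to the quotient module, of dimension $k(k+2)$. The image of $|\pp\rangle$ is a highest vector of the quotient, with eigenvalues
\[
1\qquad\text{and}\qquad\frac{(u-\ii(k-2)/2)(u-\ii k/2)}{(u+\ii(k+2)/2)(u+\ii k/2)}.
\]
These are also the eigenvalues on the highest vector of $L^a_{k-1}(u)L^b_{k+1}(u)$. By~(D), the latter module is therefore a subquotient of our quotient module. The two have the same dimension, so they are isomorphic.

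(4) The operator $G$ conserves the third component of the total spin. At an incoming site $\up$, the weight of the auxiliary pair is thus either unchanged, or raised by one while the site is flipped. If the final weight is negative, then it was negative throughout, and fewer than $k$ sites were flipped. There are at most $(|I|+1)^k$ such patterns. Each contributes a product of contractions containing at least $|I|/k-1$ consecutive factors $A=\langle\up|G|\up\rangle\Pi_<$.

The nonzero eigenvalues of $A$ are among the numbers~\eqref{eq-diag} with $d_a+d_b>k$, so that $d_a\ge1$. The first factor in~\eqref{eq-diag} then has modulus at most $1-c$, and the second at most $1$. Contractions of a fixed dimension with spectral radius at most $1-c$ form a compact set, so their powers decay at a uniform exponential rate.
\end{proof}

The singlet probability mentioned in Remark~1 is the observable
\[
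p(u;I)=\langle\pp|\,\sG(u;I)^*\,\Pi_0\,\sG(u;I)\,|\pp\rangle\in\cO_I,\qquad0\le p\le1.
\]

\begin{lemma}\label{lem-id}
Uniformly in $u$,
\begin{equation}\label{eq-id}
X_k(z;I)+X_k(\bar z;I)=\frac1{2\pi\ii}\langle\pp|\sG^{-1}\sG'|\pp\rangle+\frac{p(u;I)}{4\pi\epsilon}+O(1).
\end{equation}
Consequently:
\ben
\item $\|X_k(z;I)+X_k(\bar z;I)\|\le C(|I|+\epsilon^{-1})$. Moving the right end of $I$ by $d$ sites changes this observable by at most $C(d+\epsilon^{-1})$.
\item For each $y<\frac12$, $\|X_k(z;I)\|+\|\partial_zX_k(z;I)\|\le C_y|I|$ in the strip $|\Im z|\le y$.
\een
\end{lemma}

\begin{proof}
Add the two lines of~\eqref{eq-gauge} with $l=k$ and $z'=\bar z$, and compress with $|\pp\rangle$. This vector is fixed by $\sR$, $\sR^*$ and $B$, and is annihilated by $\Gamma$. Moreover $B$ commutes with $\Gamma$. Therefore
\[
\frac1{2\pi\ii}\langle\pp|\sG^{-1}\sG'|\pp\rangle=X_k(z;I)+X_k(\bar z;I)-\langle\pp|\sG^*\Gamma\sG|\pp\rangle.
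\]
Since $a_2(z-\bar z)=1/(4\pi\epsilon(1-\epsilon))$, we have $\Gamma=\Pi_0/(4\pi\epsilon)+O(1)$. This proves~\eqref{eq-id}.

Part~(1) follows because $\sG^{-1}\sG'$ is a sum of unitary conjugates of $G_x^{-1}G'_x$, one for each site. For~(2), let $\varphi$ be a state. The analytic function $\varphi(X_k(z;I))$ is bounded by $|I|$ on the real axis, and by~(1) its real part is $O(|I|)$ on each closed substrip. Interior estimates bound its derivative, and hence the function itself, on smaller strips. Taking the supremum over $\varphi$ gives the claim.
\end{proof}

\subsection{Macroscopic observables}

Let $\fQ$ be the $C^*$-algebra of bounded sequences in $\cO$ modulo null sequences. Denote by $\mathbf X_k(z;J)\in\fQ$ the class of $(N^{-1}X_k(z;NJ))_N$. Let $\fC$ be the unital $C^*$-subalgebra generated by the $\mathbf X_k(u;J)$ with $u$ real.

By Lemma~\ref{lem-real}(3), $\mathbf X_k(u;J)$ is additive in $J$. It is also within $C/\ell$ of the class of a normalized sum over blocks of fixed length $\ell$. Two such sums have a commutator of order $\ell/N$. Hence $\fC$ is commutative.

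By Lemma~\ref{lem-id}(2), $\mathbf X_k(z;J)$ is analytic for $|\Im z|<\frac12$. By the identity theorem it belongs to $\fC$, and is additive in $J$, throughout this strip. By Lemma~\ref{lem-id}(1), its self-adjoint part has norm at most $C_k|J|$.

For a character $\chi$ of $\fC$ we write $\chi_k(z;J)=\chi(\mathbf X_k(z;J))$. A sequence of states and a free ultrafilter on $\mathbb N$ define a state on $\fQ$, hence a probability measure on the characters of $\fC$. The sequence has the profile $\chi$ if and only if this measure is the point mass at $\chi$ for every ultrafilter. In particular, profiles are characters.

\medskip
Parts~(1) and~(2) of Proposition~\ref{prop-dens} hold for every character, as we now check. The function $2\Re\chi_k(u+\ii y;J)$ is bounded, harmonic, and even in $y$. It has boundary values for a.e.\ $u$ by Fatou's theorem. They are additive in $J$ and bounded by $C|J|$, so they have a density in $\xi$. The exceptional set of $u$ can be chosen independently of $J$, by considering rational endpoints first.

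The Poisson formula for the strip states that $\chi_k(\cdot\,;J)$ is the convolution of these boundary values with $\fs$. This is the first identity in~\eqref{eq-bt}, and the second follows from~\eqref{eq-as}. Finally, Lemma~\ref{lem-real}(1) gives $|\rt_k|\le1$.

\medskip
For $\lambda>0$ and $f\in C^1_c(\RR)$, we set, for large $N$,
\[
p_N(f;J)=\int f(u)\,p(u;NJ)\,\dd u,\qquad\text{with}\quad\epsilon=\frac\lambda{4\pi N}.
\]
The next result is the main step of the paper.

\begin{proposition}\label{prop-static}
The class of $(p_N(f;J))_N$ belongs to $\fC$. For $J=[\xi_0,\xi_1)$, its value at a character $\chi$ is $\int f(u)\,p^\chi(u;J)\,\dd u$, where
\begin{equation}\label{eq-pchi}
p^\chi(u;J)=\lambda\int_{\xi_0}^{\xi_1}\exp\Big(-\lambda\int_\xi^{\xi_1}\rt_k(u,\xi')\,\dd\xi'\Big)\rho_k(u,\xi)\,\dd\xi.
\end{equation}
\end{proposition}

\begin{proof}
{\sl Step 1: the rate equation.} Split $NJ$ into consecutive blocks $I_1,\dots,I_n$ of length $\ell=\lfloor N^{1/4}\rfloor$, the last one being possibly shorter. Put $I_{<r}=I_1\cup\dots\cup I_{r-1}$, and
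\begin{align*}
p_r&=p(u;I_{<r}),\\
D_r&=N^{-1}\big(a_k(u)|I_r|-X_{k-1}(u;I_r)-X_{k+1}(u;I_r)\big),\\
\Psi_r^y&=N^{-1}\big(X_k(u+\ii y;I_{<r})+X_k(u-\ii y;I_{<r})-X_{k-1}(u;I_{<r})-X_{k+1}(u;I_{<r})\big).
\end{align*}
On one block, replacing $G$ by $G^0$ changes $\sG^{-1}\sG'$ by $O(\ell^2\sqrt\epsilon)=O(1)$. Lemmas~\ref{lem-G}(2) and~\ref{lem-real}(4) thus give
\[
\frac1{2\pi\ii}\sG(I_r)^{-1}\sG'(I_r)=X_{k-1}(u;I_r)+X_{k+1}(u;I_r)+\Pi_0\,ND_r+O(1).
\]
Now $\sG^{-1}\sG'$ on $I_{<r}$ is the sum over $q<r$ of these block operators, conjugated by the unitaries $\sG(I_{<q})$. The latter commute with $\cO_{I_q}$. Compressing with $|\pp\rangle$ and using Lemma~\ref{lem-real}(3), we get
\[
\frac1{2\pi\ii}\langle\pp|\sG^{-1}\sG'|\pp\rangle=X_{k-1}(u;I_{<r})+X_{k+1}(u;I_{<r})+N\sum_{q<r}p_qD_q+O(N/\ell).
\]
We insert this in~\eqref{eq-id}. With $y_N=\frac12-\epsilon$, the result is
\[
p_r=\lambda\Psi^{y_N}_r-\lambda\sum_{q<r}p_qD_q+O(N^{-1/4}),
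\]
uniformly in $r$ and $u$.

The sums $T_r=\sum_{q<r}p_qD_q$ therefore obey
\[
T_{r+1}=T_r(1-\lambda D_r)+\big(\lambda\Psi_r^{y_N}+O(N^{-1/4})\big)D_r.
\]
Since $\sum_r\|D_r\|\le C$, we conclude that
\begin{equation}\label{eq-solved}
p(u;NJ)=\lambda\Psi^{y_N}_{n+1}-\lambda^2\sum_{r=1}^n\Psi^{y_N}_rD_rK_r+O(N^{-1/4}),\qquad K_r=\prod_{q>r}(1-\lambda D_q).
\end{equation}

{\sl Step 2: moving away from the edge of the strip.} Fix $0<y<\frac12$, and let $N$ be so large that $y<y_N$. Consider
\[
g^y(u)=N^{-1}\big(X_k(u+\ii y;I_{<r})+X_k(u-\ii y;I_{<r})\big).
\]
This function is harmonic in $(u,y)$ and even in $y$. By Lemma~\ref{lem-id}(1) it is bounded, uniformly in $N$ and $r$, up to $y=y_N$. Hence $g^y=\kappa*g^{y_N}$, where $\kappa$ is the even probability density with Fourier transform $\cosh(y\theta)/\cosh(y_N\theta)$. The variance of $\kappa$ is $y_N^2-y^2$.

For any $\cO$-valued function $\Phi$ of class $C^1_c$, it follows that
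\[
\Big\|\int(g^{y_N}-g^y)\,\Phi\,\dd u\Big\|=\Big\|\int g^{y_N}(\Phi-\kappa*\Phi)\,\dd u\Big\|\le C\sqrt{\tfrac14-y^2}\int\|\Phi'\|\,\dd u.
\]
We apply this with $\Phi=f$ and with $\Phi=fD_rK_r$. By Lemma~\ref{lem-id}(2), $D_rK_r$ and its $u$-derivative are $O(\ell/N)$, while $n=O(N/\ell)$. So, after integration against $f$, we may replace $y_N$ by $y$ in~\eqref{eq-solved} at the cost of an error $O((\frac14-y^2)^{1/2})$, uniformly in $N$.

{\sl Step 3: Riemann sums.} The $D_q$ have disjoint supports, so $K_r=\exp(-\lambda\sum_{q>r}D_q)+o(1)$. Divide $J$ into subintervals $J'$ of length at most $\gamma$. As $I_r$ runs through $NJ'$, the operators $\Psi_r^y$ and $K_r$ vary by $O(\gamma)+o(1)$; for $\Psi^y_r$ this is Lemma~\ref{lem-id}(1) at the fixed value $y$. The corresponding $D_r$ add up to
\[
N^{-1}\big(a_k(u)|NJ'|-X_{k-1}(u;NJ')-X_{k+1}(u;NJ')\big)+o(1).
\]
Thus, up to $O(\gamma)+o(1)$, the sum in~\eqref{eq-solved} with $y$ in place of $y_N$ is a Riemann--Stieltjes sum made of representatives of elements of $\fC$. These are Lipschitz in $u$ uniformly in $N$, so integration in $u$ commutes with the passage to $\fQ$.

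Letting $\gamma\to0$ and then $y\uparrow\frac12$ shows that the class of $p_N(f;J)$ lies in the closed algebra $\fC$. Put $\cN(\xi)=\int_{\xi_0}^\xi\rho_k$ and $\cZ(\xi)=\int_{\xi_0}^\xi\rt_k$. By dominated convergence, the value of this class at $\chi$ is the integral against $f$ of
\[
\lambda\,\cN(\xi_1)-\lambda^2\int_{\xi_0}^{\xi_1}\cN(\xi)\,\ee^{-\lambda(\cZ(\xi_1)-\cZ(\xi))}\,\dd\cZ(\xi).
\]
An integration by parts turns this into~\eqref{eq-pchi}.
\end{proof}

\subsection{Proof of Propositions~\ref{prop-dens} and~\ref{prop-fix}}

Only Part~(3) of Proposition~\ref{prop-dens} remains, and we prove it for every character. Since $0\le p\le1$, Proposition~\ref{prop-static} gives $0\le p^\chi(u;J)\le1$ for a.e.\ $u$, all $\lambda$ and all $J$. Here one treats rational $\lambda$ and endpoints first, and then uses continuity.

Let $\xi$ be a Lebesgue point of $\rho_k(u,\cdot)$ and $\rt_k(u,\cdot)$. Take $J=[\xi,\xi+\theta/\lambda)$ and let $\lambda\to\infty$. This yields
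\[
0\le\rho_k(u,\xi)\int_0^\theta\ee^{-s\rt_k(u,\xi)}\,\dd s\le1\qquad\text{for all }\theta>0.
\]
So, almost everywhere, either $0<\rho_k\le\rt_k$ or $\rho_k=0$. In both cases $\rh_k\ge\min(\rt_k,0)$.

Let $m_k$ be the essential supremum of the negative part of $\rt_k$, with $m_0=0$. By~\eqref{eq-bt} and $\int\fs=\frac12$, Lemma~\ref{lem-max} applies to $(m_k)$. Hence $\rt_k\ge0$, and Part~(3) follows.

\medskip
We turn to Proposition~\ref{prop-fix}. Let $\mathcal T_{\xi,t}(Z)$ denote the right-hand side of~\eqref{eq-fix}. The map $\mathcal T_{\xi,t}$ is order preserving. It satisfies a comparison principle: if $Z\le\mathcal T_{\xi,t}(Z)$ and $Z'\ge\mathcal T_{\xi,t}(Z')$ are both bounded, then $Z\le Z'$. Indeed, Lemma~\ref{lem-max} applies to $m_k=\operatorname{ess\,sup}_u(Z_k-Z_k')_+$. This gives uniqueness.

Since $|\fs'|\le\pi\fs$, we have $\mathcal T_{\xi,t}\le\mathcal T_{\xi',t'}$ whenever $\xi'-\xi\ge\pi|t'-t|$. Together with the comparison principle, this gives~\eqref{eq-cone}.

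Integrating~\eqref{eq-bt} shows that $Z^0(\cdot,\xi)$ is a bounded fixed point of $\mathcal T_{\xi,0}$. The iterates of $\mathcal T_{\xi,t}$ started at $Z^0(\cdot,\xi-\pi|t|)$ therefore increase, and stay below $Z^0(\cdot,\xi+\pi|t|)$. Their limit is a solution, and
\begin{equation}\label{eq-sandwich}
Z^0(\cdot,\xi-\pi|t|)\le Z(\cdot,\xi,t)\le Z^0(\cdot,\xi+\pi|t|).
\end{equation}
In particular, only the values of $F_{k,u}$ on the range of $Z^0_k(u,\cdot)$ are involved.\qed

\subsection{Time evolution of the singlet probability}

We work in the Hilbert space of configurations with finitely many spins $\dn$. There, $H$ is a self-adjoint operator that implements $\tau$. Let $E_w$ project on the configurations whose spins $\dn$ all lie in $N[-w,w)$. Fix $t$, and set $w_+=w+v_0|t|+1$.

We need two properties of these projections. First,
\begin{equation}\label{eq-window}
\big\|(1-E_{w_+})\,\ee^{\ii sH}E_w\big\|\le C\ee^{-cN}\qquad\text{for }|s|\le N|t|.
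\end{equation}
To see this, apply~(A) to the projection on $\dn$ at each site outside $N[-w_+,w_+)$, and sum over these sites.

Second, every representative $(A_N)$ of an element of $\fC$ satisfies
\begin{equation}\label{eq-comm}
\lim_{N\to\infty}\|[A_N,E_w]\|=0.
\end{equation}
It suffices to check this on generators. By additivity we may assume that $J$ lies either inside or outside $[-w,w)$. Then $X_k(u;NJ)$ commutes with $E_w$, because it conserves the number of spins $\dn$ in $NJ$.

\begin{proposition}\label{prop-dyn}
Given $w$ and $t$, let $J=[-\Lambda,\Lambda)$ with $\Lambda$ large enough. Then, for all $k\ge1$, $\lambda>0$ and $f\in C^1_c(\RR)$,
\[
\lim_{N\to\infty}\Big\|\Big(\tau^{Nt}\big(p_N(f;J)\big)-p_N\big(\ee^{\lambda ta_k'}f;J\big)\Big)E_w\Big\|=0.
\]
\end{proposition}

\begin{proof}
Let $w_1=w_+$, $w_2=(w_1)_+$ and $\Lambda\ge(w_2)_++1$. Write $NJ=\{m,\dots,n\}$ and $\sG=\sG(u;NJ)$, and define
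\[
b=\langle\eta|\sG|\pp\rangle\in\cO_{NJ}.
\]
By Lemma~\ref{lem-G}(3), $b^*b=p(u;NJ)+O(\sqrt\epsilon)$. All estimates below are uniform for $u$ in the support of $f$.

Let $\sG'_x$ be $\sG$ with only the factor $G_x$ differentiated. Summing~\eqref{eq-suth} over the bonds gives
\begin{equation}\label{eq-bdry}
[H,\sG]=\ii\sG'_n-\ii\sG'_m+[h_{m-1}+h_n,\sG].
\end{equation}
In particular $\|[H,b]\|\le C$.

Apply~\eqref{eq-bdry} to $|\pp\rangle\otimes\psi$, where $\psi$ is a unit vector in the range of $E_{\Lambda-1}$. The operators $h_{m-1}$ and $h_n$ annihilate $\psi$. Since $G_m(u)$ fixes $|\pp\rangle\otimes|\up\rangle$ for all $u$, the remaining terms at the left end vanish as well.

At the right end we pair with $\langle\eta|$. Only the components in which the auxiliary pair reaches the site $n$ with weight $0$ or $-1$ contribute. By then the pair has crossed at least $N/2$ sites in the state $\up$, so the component of weight $-1$ has norm $O(\ee^{-cN})$, by Lemma~\ref{lem-G}(4). In the component of weight $0$ the site $n$ remains $\up$, and $h_n$ gives zero. By Lemma~\ref{lem-G}(3), $G_n$ and $G_n'$ contribute the factors $\phi_k(u+\ii\epsilon)$ and $\phi_k'(u+\ii\epsilon)$, respectively. Since $\ii\phi_k'/\phi_k=-2\pi a_k$, we have shown that
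\[
\big\|\big([H,b]+2\pi a_k(u+\ii\epsilon)\,b\big)E_{\Lambda-1}\big\|\le C\ee^{-cN}.
\]

As $\Im a_k(u+\ii\epsilon)=O(1/N)$, Duhamel's formula and~\eqref{eq-window} give
\[
\tau^{Nt}(b)E_{w_2}=\ee^{-2\pi\ii Nt\,a_k(u+\ii\epsilon)}\,b\,E_{w_2}+o(1).
\]
The squared modulus of the scalar factor tends to $\ee^{\lambda ta_k'(u)}$, because $4\pi N\epsilon=\lambda$. Let $A=\tau^{Nt}(p_N(f;J))$ and $A'=p_N(\ee^{\lambda ta_k'}f;J)$. Multiplying the last relation by its adjoint and integrating against $f$, we find
\[
E_{w_2}(A-A')E_{w_2}=o(1).
\]

It remains to remove the projection on the left. By Proposition~\ref{prop-static}, \eqref{eq-comm} applies to $p_N(f;J)$ and to $A'$. Thus $(1-E_{w_2})A'E_w=o(1)$. Using~\eqref{eq-window} twice, with~\eqref{eq-comm} for $E_{w_1}$ in between, we also get $(1-E_{w_2})AE_w=o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-ghd}}

Fix $t$ and an interval $J_0\subset[-w_0,w_0]$. We must show that, for all $k$ and $u$, the observable $N^{-1}X_k(u;NJ_0)$ concentrates at the predicted value in the state $\nu_N\circ\tau^{Nt}$.

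\medskip\noindent{\sl Step 1: truncation.}
Choose $w>w_0+(v_0+\pi)|t|$. By~(A), we may replace $\nu_N$ by its restriction to $N[-w,w)$, tensored with the state $\up$ on all other sites. The new states are density matrices supported by $E_w$. Since $X_k(u;I)$ annihilates the state $|\up\cdots\up\rangle$, they have a profile $\chi$, which agrees with the original one on $[-w,w)$. Take $\Lambda>w$ as in Proposition~\ref{prop-dyn}, and let $J=[-\Lambda,\Lambda)$.

Fix a free ultrafilter. Let $\tilde\chi$ be a character in the support of the measure defined by the sequence $(\nu_N\circ\tau^{Nt})$. We mark its densities with a tilde. It suffices to show that $\tilde\chi_k(u;J_0)$ has the predicted value for every such $\tilde\chi$.

\medskip\noindent{\sl Step 2: conserved quantities.}
By Proposition~\ref{prop-static}, the observable $p_N(\ee^{\lambda ta_k'}f;J)$ has vanishing variance in the states $\nu_N$. By Proposition~\ref{prop-dyn}, $p_N(f;J)$ has vanishing variance in the states $\nu_N\circ\tau^{Nt}$, with the same limiting mean. The corresponding continuous function of the character is therefore constant on the support. Hence, for a.e.\ $u$ and all $\lambda>0$,
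\begin{equation}\label{eq-cons}
p^{\tilde\chi}(u;J)=\ee^{\lambda ta_k'(u)}\,p^\chi(u;J).
\end{equation}

For $|\xi|\le\Lambda$ define
\begin{align*}
\cN_k(u,\xi)&=\int_{-\Lambda}^\xi\rho_k,&\cZ_k(u,\xi)&=a_k(u)\xi-(\chi_{k-1}+\chi_{k+1})(u;[-\Lambda,\xi)),\\
\tilde\cN_k(u,\xi)&=\int_{-\Lambda}^\xi\tilde\rho_k,&\tilde\cZ_k(u,\xi)&=a_k(u)\xi-a_k'(u)t-(\tilde\chi_{k-1}+\tilde\chi_{k+1})(u;[-\Lambda,\xi)).
\end{align*}
The $\xi$-derivatives of $\cZ_k$ and $\tilde\cZ_k$ are the total densities of $\chi$ and $\tilde\chi$.

Dividing~\eqref{eq-cons} by $\lambda$ and letting $\lambda\to0$ gives $\tilde\cN_k(u,\Lambda)=\cN_k(u,\Lambda)$. The first identity in~\eqref{eq-bt} can be written as
\[
\chi_k(\cdot\,;J)=\fs*\big(\cN_k(\cdot,\Lambda)+\chi_{k-1}(\cdot\,;J)+\chi_{k+1}(\cdot\,;J)\big),
\]
and the same holds for $\tilde\chi$. Lemma~\ref{lem-max}, applied to $\sup_u|\tilde\chi_k(u;J)-\chi_k(u;J)|$, shows that $\tilde\chi_k(u;J)=\chi_k(u;J)$. So $\tilde\cZ_k(u,\Lambda)=\cZ_k(u,\Lambda)-a_k'(u)t$, and~\eqref{eq-cons} becomes
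\[
\int_J\ee^{\lambda\tilde\cZ_k(u,\xi)}\,\tilde\rho_k(u,\xi)\,\dd\xi=\int_J\ee^{\lambda\cZ_k(u,\xi)}\,\rho_k(u,\xi)\,\dd\xi\qquad\text{for all }\lambda>0.
\]
A compactly supported measure is determined by its Laplace transform. Hence the image of $\tilde\rho_k\,\dd\xi$ under $\tilde\cZ_k(u,\cdot)$ and the image of $\rho_k\,\dd\xi$ under $\cZ_k(u,\cdot)$ are the same measure $\mu_{k,u}$.

\medskip\noindent{\sl Step 3: the fixed point equation.}
By Proposition~\ref{prop-dens}(3), which holds for all characters, $\cZ_k$ and $\tilde\cZ_k$ are nondecreasing in $\xi$, and $\mu_{k,u}$ has a density with values in $[0,1]$. The function $\mathcal F_{k,u}(\zeta)=\zeta-\mu_{k,u}((-\infty,\zeta])$ is thus nondecreasing and $1$-Lipschitz, and
\[
\cZ_k-\cN_k=\mathcal F_{k,u}(\cZ_k),\qquad\tilde\cZ_k-\tilde\cN_k=\mathcal F_{k,u}(\tilde\cZ_k).
\]
By~\eqref{eq-bt},
\[
\fs*(\tilde\cZ_k-\tilde\cN_k)=\fs*(a_k\xi-a_k't)-\tilde\chi_k(\cdot\,;[-\Lambda,\xi)).
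\]
Combined with~\eqref{eq-as}, this shows that $\tilde\cZ(\cdot,\xi)$ is a bounded solution of~\eqref{eq-fix} at $(\xi,t)$, with $\mathcal F$ in place of $F$. Likewise, $\cZ(\cdot,\xi)$ is such a solution at $(\xi,0)$.

Subtract the equation satisfied by $\cZ(\cdot,0)$. Then $\hat Z(\cdot,\xi)=\tilde\cZ(\cdot,\xi)-\cZ(\cdot,0)$ solves~\eqref{eq-fix} at $(\xi,t)$, with $F$ replaced by
\[
\hat F_{k,u}(\zeta)=\mathcal F_{k,u}\big(\zeta+\cZ_k(u,0)\big)-\mathcal F_{k,u}\big(\cZ_k(u,0)\big).
\]
For $|\xi'|\le w$ we have $\cZ(\cdot,\xi')-\cZ(\cdot,0)=Z^0(\cdot,\xi')$. Moreover $\hat F_{k,u}=F_{k,u}$ on $Z^0_k(u,[-w,w])$.

Let $|\xi|\le w_0$. By the comparison principle for $\hat F$, the function $\hat Z(\cdot,\xi)$ satisfies the bounds~\eqref{eq-sandwich}. It therefore takes its values where $\hat F=F$, and uniqueness gives $\hat Z(\cdot,\xi)=Z(\cdot,\xi,t)$. The densities of $\tilde\chi$ on $J_0$ are thus given by~\eqref{eq-sol}. By~\eqref{eq-bt} they determine $\tilde\chi_k(u;J_0)$, as required.

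\medskip\noindent{\sl Step 4: the differential equations.}
By~\eqref{eq-sol}, $Z$ is Lipschitz in $\xi$. By~\eqref{eq-cone} it is then Lipschitz in $(\xi,t)$, with $|\partial_tZ|\le\pi\,\partial_\xi Z$. Set $v_k=-\partial_tZ_k/\partial_\xi Z_k$, and $v_k=0$ where the denominator vanishes.

The chain rule for Lipschitz functions gives $\partial_tF_{k,u}(Z_k)=-v_k\rh_k$ almost everywhere. Hence $Z_k-F_{k,u}(Z_k)$ has $\xi$-derivative $\rho_k$ and $t$-derivative $-v_k\rho_k$. This is the first equation in~\eqref{eq-ghd}. The second is the $t$-derivative of~\eqref{eq-fix}.\qed

\subsection{Proof of Theorem~\ref{thm-ep}}

{\bf(1)} By Lemma~\ref{lem-real}(3), $N^{-1}X_k(u;NJ)$ is uniformly approximated by averages of translates of local observables. By~(B), it therefore converges on the GNS vector of $\omega_\beta$ to a scalar proportional to $|J|$. This vector is separating, so the convergence is strong. It thus holds in every $\omega_\beta$-normal state, and in particular in the half-chain KMS states.

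Consequently $\omega$ has the profile of $\omega_{\beta_L}$ for $\xi<0$ and that of $\omega_{\beta_R}$ for $\xi>0$. The functions~\eqref{eq-F2} are an admissible choice for this profile, and Theorem~\ref{thm-ghd} applies.

\medskip\noindent{\bf(2)} Complex conjugation in the $\sigma^3$ basis preserves $H$, and hence $\omega_\beta$. It maps $j_x$ to $-j_x$ and $X_k(u;I)$ to $X_k(-u;I)$. So $\omega_\beta(j_x)=0$, and $n_k^\beta$ is even in $u$.

Fix $\Lambda>v_0+\pi$, and let $\bar j_N$ be the average of $j_x$ over $x\in N[\Lambda,\Lambda+1)$. As in~(1), $\|\bar j_N\Omega\|\to0$. By~(A), for $0\le s\le N$ the evolution $\tau^s(\bar j_N)$ agrees, up to $o(1)$, with the decoupled evolution, which preserves $\omega$. Thus $\|\tau^s(\bar j_N)\Omega\|\to0$, uniformly in such $s$.

Now average the identity
\[
\int_0^N\tau^s(j_0-j_x)\,\dd s=(\tau^N-\mathrm{id})\sum_{0\le x'<x}h_{x'}
\]
over $x\in N[\Lambda,\Lambda+1)$. By~\eqref{eq-energy} and Part~(1),
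\[
\lim_{N\to\infty}\frac1N\int_0^N\tau^s(j_0)\,\Omega\,\dd s=2\pi\int_\Lambda^{\Lambda+1}\big(\chi_1^1(0;[0,\xi))-\chi^0_1(0;[0,\xi))\big)\,\dd\xi\;\,\Omega .
\]
By~\eqref{eq-bt} and~\eqref{eq-sol}, the integrand equals
\[
\int\fs(u)\Big(F_{1,u}(Z_1(u,0,1))-\big[F_{1,u}(Z_1(u,\xi,1))-F_{1,u}(Z_1(u,\xi,0))\big]\Big)\dd u.
\]

For $\xi\ge\pi$, both $Z(\cdot,\xi,1)$ and $Z(\cdot,\xi,0)$ are nonnegative, by~\eqref{eq-sandwich}. Their difference then solves a linear equation of the form~\eqref{eq-fix}, with the even coefficients $1-n_k^{\beta_R}$ and the odd source $-\delta_{k1}\fs'$. By uniqueness, this difference is odd in $u$. The square bracket is therefore odd and does not contribute, so the limit is $\cJ\Omega$.

The time averages are bounded and $\Omega$ is separating, so the convergence is strong. The restriction to integer times is clearly immaterial. The statements about $\omega_+$ follow from this and~\eqref{eq-sigma}.

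\medskip\noindent{\bf(3)} Let $\Omega_{\bar\nu}$ be the vector representing $\bar\nu$ in the natural cone. Since $\bar\nu$ is invariant under the modular group, $\log\Delta_\omega\,\Omega_{\bar\nu}=0$. By~\eqref{eq-relmod} and~\eqref{eq-Q}, $Q_{\nu,t}$ is thus the spectral measure of $-\log\Delta_\omega+\Sigma_t$ for the vector $\Omega_{\bar\nu}$. It follows that
\[
\int\Big(\frac st-(\beta_R-\beta_L)\cJ\Big)^2\dd Q_{\nu,t}(s)=\Big\|\Big(\frac{\Sigma_t}t-(\beta_R-\beta_L)\cJ\Big)\Omega_{\bar\nu}\Big\|^2.
\]
The right-hand side tends to zero by~\eqref{eq-sigma} and Part~(2).\qed

\end{document}
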